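\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{Mthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem*{spp}{The Second Pinching Problem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\op}{\mathrm{op}}
\numberwithin{equation}{section}

\begin{document}

\title[The second pinching problem]{On the second pinching problem for embedded minimal hypersurfaces in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chern conjecture; second pinching problem; rigidity theorem; first eigenvalue}
\subjclass[2020]{53C24; 53C42; 58J50}

\begin{abstract}
We solve the second pinching problem in the stronger version of Chern's conjecture for embedded hypersurfaces of all sufficiently large dimensions. If $n$ is large and $M$ is a compact embedded minimal hypersurface of $\mathbb S^{n+1}$ whose second fundamental form has squared length $n\le S\le 2n$, then $M$ is a Clifford torus. The function $S$ is not assumed constant. We also prove Yau's first eigenvalue conjecture under the same pinching condition, in every dimension.
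\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected minimal hypersurface in the unit sphere $\mathbb S^{n+1}$, and let $S$ be the squared length of its second fundamental form. Simons \cite{Si}, Lawson \cite{La} and Chern--do Carmo--Kobayashi \cite{CDK} showed that $S\le n$ leaves two possibilities: a great sphere, with $S\equiv0$, or a Clifford torus $\mathbb S^k(\sqrt{k/n})\times\mathbb S^{n-k}(\sqrt{(n-k)/n})$, with $S\equiv n$. Chern conjectured that the constant values of $S$ form a discrete set. The next known value is $2n$, taken by Cartan's isoparametric hypersurfaces in dimensions $3,6,12,24$. The stronger version of the conjecture (see \cite{LXX}) drops the constancy of $S$. Its first open case is part (ii) of the following.

\begin{spp}
Suppose that $n\le S\le2n$.\\
{\rm(i)} If $S$ is constant, must it equal $n$ or $2n$?\\
{\rm(ii)} Must $S\equiv n$ or $S\equiv2n$ hold without that assumption?
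\end{spp}

Peng--Terng \cite{PT1,PT2} obtained the first results on both parts in 1983. For constant $S>n$, the lower bound was raised to $\frac43n$ by Yang--Cheng \cite{YC} and to $\frac{10}7n$ by Suh--Yang \cite{SY}. In 2026, Cheng--Li--Wei--Yin \cite{CLWY} reached $\frac32n$ and Li--Xu--Xu--Zhao \cite{LXXZ} reached $\frac85n$. Guan \cite{Gu} and Ge--Tan--Yan--Zhang \cite{GTYZ} obtained $2n$ when the sum of the cubes of the principal curvatures is also constant.

Much less is known about part (ii). After work of Ding--Xin \cite{DX} and Xu--Xu \cite{XX}, Lei--Xu--Xu \cite{LXX} proved the following.

\begin{theorem}
If $n\le S\le n+\frac n{18}$, then $M$ is a Clifford torus.
\end{theorem}

For embedded $M$, Li--Zhao \cite{LZ} recently obtained a small explicit gap above $n$ for $\max S$, with no lower bound on $S$. In this paper we obtain the whole conjectured interval for embedded hypersurfaces of large dimension.

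\begin{Mthm}
There is an integer $n_0$ with the following property. If $n\ge n_0$ and $M$ is a compact embedded minimal hypersurface in $\mathbb S^{n+1}$ with $n\le S\le2n$, then $S\equiv n$ and $M$ is a Clifford torus.
\end{Mthm}

The proof passes through Yau's conjecture that a compact embedded minimal hypersurface has first eigenvalue $\lambda_1=n$. Choi--Wang \cite{CW} proved $\lambda_1\ge n/2$, and Chen \cite{Ch} recently proved the conjecture for constant $S$. The next theorem answers the case $k=2$ of \cite[Problem 4.1(ii)]{LXX} for embedded hypersurfaces.

\begin{theorem}\label{yau}
Let $M$ be a compact embedded minimal hypersurface in $\mathbb S^{n+1}$, $n\ge2$, with $n\le S\le 2n$. Then $\lambda_1=n$, and the coordinate functions span the first eigenspace.
\end{theorem}

There are three ingredients. In Section 3 we prove Theorem \ref{yau} together with a uniform gap above $n$. From Chen we take the idea of applying the Choi--Wang argument to a single-layer potential and testing its Hessian in a collar. The new points are to feed the Poincar\'e inequality of $M$ back into this test, and to exploit the vanishing trace of the Hessian. In Section 4 we use the gap to show that a sequence of counterexamples with $n\to\infty$ has, on average, $S=(2-o(1))n$ and principal curvatures $o(\sqrt n)$. In Section 5 we extract a cubic form which almost satisfies Cartan's equation. This contradicts a theorem of Zel'manov--Skosyrskii on Jordan nil-algebras.

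\section{Embedded minimal hypersurfaces in a sphere}

From now on $M$ is compact, embedded and minimal, $n\ge2$, and $n\le S\le2n$. We dilate by $\sqrt{2n}$, so that $M$ lies in the sphere $\mathbb S\subset\mathbb R^{n+2}$ of curvature $r^2=\frac1{2n}$. Let $X$ be the position vector, $\nu$ a unit normal, and $B=-d\nu$ the shape operator. Put
\[
L=-\Delta_M,\qquad \sigma=|B|^2=\frac S{2n}\in[\tfrac12,1],\qquad \delta=1-\sigma,\qquad f_k=\tr B^k .
\]
Write $X_a=\ip Xa$ and $\nu_a=\ip\nu a$. The symbol $\top$ denotes projection to $TM$, $D$ is the Euclidean derivative, and $|\cdot|$ is the Hilbert--Schmidt norm. The integral $\int$ and the norms $\|\cdot\|_p$, $\|\cdot\|=\|\cdot\|_2$ refer to the \emph{probability} measure on $M$. We write $\|\cdot\|_{\mathbb S}$ for the $L^2$ norm of the probability measure on $\mathbb S$. Constants implied by $\lesssim$ and $O(\cdot)$ never depend on $n$ or $M$.

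Minimality, the Gauss and Codazzi equations, and Simons' formula give
\begin{gather}
LX=\tfrac12X,\quad L\nu=\sigma\nu,\quad \mathrm{Ric}=(\tfrac12-r^2)I-B^2,\quad \int|\nabla B|^2=\int\sigma(\sigma-\tfrac12),\label{basic}\\
\dv B=0,\qquad\dv B^2=\tfrac12\nabla\sigma,\qquad\dv B^3=\tfrac13\nabla f_3+\tfrac12B\nabla\sigma.\label{divB}
\end{gather}
For $R:M\to\mathbb R^{n+2}$ we have
\begin{equation}\label{tan}
\nabla R^\top=(dR)^\top+\ip R\nu B-r^2\ip RXI .
\end{equation}
For a function $g$ and a tangent field $W$, Bochner's formulas give
\begin{equation}\label{boch}
\|\nabla^2g\|^2\le\|Lg\|^2+\|\nabla g\|^2,\qquad\|\dv W\|^2\le\|\nabla W\|^2+\|W\|^2 .
\end{equation}
If $R$ is a homogeneous polynomial of degree $k$, then on $M$
\begin{equation}\label{LR}
LR=\kappa_kR+D^2R(\nu,\nu)-\Delta_{\mathbb R^{n+2}}R,\qquad\kappa_k=\frac{k(k+n-1)}{2n}.
\end{equation}

\begin{lemma}\label{tube}
Let $c=(1+r^2z^2)^{-1/2}$. The map $y=c(X+z\nu)$ embeds $M\times[-1,1]$ in $\mathbb S$. Its volume element is $c^2J\,dM\,dz$, where $J=c^n\det(I-zB)$ satisfies $1-z^2\le J\le1$.
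\end{lemma}

\begin{proof}
The normal exponential map of a compact embedded minimal hypersurface of a sphere is an embedding up to the least focal distance; see \cite[Theorem 3]{Ho} or \cite[Proposition 2.1]{DSS}. This applies because $\tr B=0$ and $|B|\le1$ give $|B|_{\op}<1$. The bound $J\le1$ is the arithmetic--geometric mean inequality. Since $-(\log(1-t)+t)/t^2$ is positive and increasing, $\det(I-zB)\ge(1-|z|)e^{|z|}$. Finally $c^n\ge e^{-z^2/4}$ and $e^{|z|-z^2/4}\ge1+|z|$.
\end{proof}

In the next lemma, maps take values in any Euclidean space.

\begin{lemma}\label{poly}
{\rm(i)} A polynomial $R$ of degree at most $k$ satisfies $\|R\|_p\le C_{k,p}\|R\|_{\mathbb S}$ for $p<\infty$.

{\rm(ii)} For $g\in H^1(M)$ and $k\ge1$ there is a polynomial $R$ of degree at most $k$ with $\|R\|_{\mathbb S}\lesssim\|g\|_{H^1}$ and $\|g-R\|\lesssim k^{-1/4}\|g\|_{H^1}$.

{\rm(iii)} If $0\le\chi\le1$ and $\int\chi\to0$, then $\int\chi|g|^2=o(1)\|g\|_{H^1}^2$, uniformly in $g$, $M$ and $n$.

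{\rm(iv)} Let $R=\Theta(X,\dots,X)$, where $\Theta$ is $k$-linear. Then $\|DR\|_{\mathbb S}+\|LR\|\le C_k\|R\|_{\mathbb S}$. Moreover $\|R\|_{\mathbb S}\le C_k\max|\Theta'|$, where $\Theta'$ runs over $\Theta$ and its contractions in disjoint pairs of these $k$ slots.
\end{lemma}

\begin{proof}
On $|z|\le\frac12$ the metric and volume element are uniformly comparable to those of the product. Hence $\mathrm{Vol}(M)\lesssim\mathrm{Vol}(\mathbb S)$. The reverse inequality holds because $M$ has at least the volume of a great sphere. Integrating in $z$ now gives
\begin{equation}\label{trace}
\|v\|^2\lesssim\|v\|_{\mathbb S}^2+\|v\|_{\mathbb S}\|\overline\nabla v\|_{\mathbb S}.
\end{equation}
On $\mathbb S$, the $L^p$ norm of a spherical harmonic of degree $k$ is at most $(p-1)^{k/2}$ times its $L^2$ norm for $p\ge2$ \cite{Be}. Applying \eqref{trace} to $|R|^{p/2}$ proves (i).

For (ii), extend $g$ to $\mathbb S$ as $(1-2|z|)_+g$, and let $R$ be the part of degree at most $k$ of this extension. The remainder $v$ satisfies $\sqrt k\|v\|_{\mathbb S}\lesssim\|\overline\nabla v\|_{\mathbb S}\lesssim\|g\|_{H^1}$, so \eqref{trace} applies. Part (iii) follows from (i) and (ii).

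For homogeneous $R$, the norm $\|R\|_{\mathbb S}$ is comparable to the $L^2$ norm for the Gaussian measure of covariance $2I$. The Hermite expansion of $R$, together with \eqref{LR} and (i), gives (iv).
\end{proof}

\begin{lemma}\label{slab}
If $|a|=1$ and $0<\tau\le1$, the set $\{|X_a|<\tau\}\subset M$ has measure $O(\tau^{1/9})$.
\end{lemma}

\begin{proof}
The function $w=1-\nu_a^2$ satisfies $\Delta w\ge1-3w$ and $|\nabla w|^2\le4w$. Multiply the first inequality by $(w+t)^{-1/8}$, integrate, and let $t\downarrow0$. This gives $\int w^{-1/8}\le6$. Testing $LX_a=\frac12X_a$ against the truncation of $X_a$ at $\pm\tau$ gives $\int_{\{|X_a|<\tau\}}|\nabla X_a|^2\le\tau$. Since $w=|\nabla X_a|^2+r^2X_a^2$, the integral of $w$ over this set is at most $2\tau$. Now apply H\"older's inequality.
\end{proof}

\section{A gap above the first eigenvalue}

In this section we prove the following quantitative form of Theorem \ref{yau}.

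\begin{theorem}\label{gap}
There is an absolute constant $c_0>0$ such that every eigenfunction of $L$ orthogonal to $1$ and to all $X_a$ has eigenvalue at least $\frac12+c_0$.
\end{theorem}

Let $L\phi=\ell\phi$ be such an eigenfunction, with $\|\phi\|=1$. Put $\rho=2\ell$ and $s=\int\sigma\phi^2$. Until the last paragraph of this section we assume that \emph{$\ell$ is the first positive eigenvalue}, so that $\rho\le1$.

Since $\phi\,dM$ has no spherical harmonics of degree $0$ or $1$, there is a function $u$ on $\mathbb S$, also without such harmonics, satisfying
\[
-\overline\Delta u-(n+1)r^2u=2\phi\,dM .
\]
It is continuous, it is smooth up to $M$ from each side, and $u_z(0-)-u_z(0+)=2\phi$. Off $M$ put
\[
Y=\overline\nabla u+r^2u\,y,\qquad F=dY=\overline\nabla^2u+r^2uI .
\]
The tensor $F$ is symmetric and trace-free. Let $Q=\int u\phi$.

\begin{lemma}\label{reilly}
We have $Q>0$, $\rho>\frac12$, and $\mathrm{Vol}(M)^{-1}\int_{\mathbb S\setminus M}|F|^2=(2\rho-1)Q$.
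\end{lemma}

\begin{proof}
Divide all ambient integrals by $\mathrm{Vol}(M)$. Green's formula gives $2Q=\int_{\mathbb S}(|\overline\nabla u|^2-(n+1)r^2u^2)>0$. Add Reilly's formulas \cite{Re} for the two sides of $M$. The terms containing $B$ cancel, leaving
\[
\int_{\mathbb S\setminus M}\Big((\overline\Delta u)^2-|\overline\nabla^2u|^2-\tfrac12|\overline\nabla u|^2\Big)=-4\int\phi Lu=-2\rho Q .
\]
These two identities give the formula. If $F=0$, the jump $2\phi\nu$ of $Y$ is constant. This is impossible because $\phi$ changes sign.
\end{proof}

We use $\mathbb R^{n+2}$-valued one-forms on $M$, with $L^2$ product $(\cdot,\cdot)$. For such a form $\Xi$, write $\Xi B=\Xi\circ B$, and split its values as $\Xi^\top+\Xi^\perp$. Define
\[
\alpha=d\phi\otimes\nu,\qquad\beta=\phi B,\qquad V=\nabla\phi+r^2\phi X,\qquad\theta=\frac\ell{\ell+r^2}.
\]
Then $\|V\|^2=\ell/\theta$, and $\int V=0$ because $\phi\perp X_a$. Put $Z=\theta L^{-1}V$, taken componentwise with mean zero, and
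\[
\zeta=dZ,\qquad\gamma=(\zeta,\alpha B),\qquad\tau=\|\alpha B\|^2/\ell\le1 .
\]

\begin{lemma}\label{zeta}
We have $0<\gamma\le\frac14$, $\ \|\zeta^\perp\|^2\ge\dfrac{2\gamma^2}\tau$, and $\|\zeta\|^2\le1-\dfrac{(\tau-\gamma)^2}{2\tau}$.
\end{lemma}

\begin{proof}
Let $T=\nabla^2\phi+r^2\phi I$ and $V^-=\nabla\phi-r^2\phi X$. Then $dV=T+\alpha B$, and \eqref{basic} gives
\[
LV=R-\tfrac{1-\rho}2V^-,\qquad R:=-2\dv(\alpha B)=2B^2\nabla\phi-2\ip BT\nu .
\]
Pairing with $V$ gives $\|T\|^2=\tau\ell-\frac{1-\rho}2(\ell-r^2)\le\tau\ell$. Hence $\|R\|^2\le8\tau\ell$. Pairing with $Z$ gives $2\gamma=\ell+\frac{1-\rho}2(Z,V^-)$. Since $|(Z,V^-)|\le1$, we obtain $\rho-\frac12\le2\gamma\le\frac12$. The second assertion follows from $\gamma^2\le\tau\ell\|\zeta^\perp\|^2$.

On maps of mean zero, the form $\mathcal D(v,v')=(v,v')-\ell(L^{-1}v,v')$ satisfies $0\le\mathcal D(v,v)\le\|v\|^2$. We have
\[
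\mathcal D(\theta V,\theta V)=\ell(\theta-\|\zeta\|^2),\qquad\mathcal D(\theta V,R)=2\ell(\theta\tau-\gamma).
\]
The Cauchy--Schwarz inequality for $\mathcal D$ gives $\|\zeta\|^2\le\theta-(\theta\tau-\gamma)^2/(2\tau)$. The right side increases with $\theta\in[0,1]$.
\end{proof}

We next construct a test tensor in the collar. On $[0,1]$ define
\begin{gather*}
w=1-z^2,\qquad W=\int_z^1w,\qquad q=1.2(1-z)w,\qquad p=\int_z^1q,\\
d=(1.3-0.7z)w,\qquad e=zd+2.1W .
\end{gather*}
All these functions are nonnegative, $W(0)=\frac23$, and $p(0)=\frac12$. Set
\begin{align*}
\Xi_0&=q\zeta+e\,\alpha B-0.8zw\,\beta B,\\
\Xi_1&=-zq\,\zeta B-(d+\theta p)\alpha+(0.8-0.7z)w\beta,\\
\xi&=c^2\big[\big(0.65\rho+0.8\sigma+0.35(1-\rho)z\big)W+\theta r^2zp\big]-0.7w,\\
\mathcal C&=\int_0^1\Big(\sum_{i=0,1}\big(\|\Xi_i^\top\|^2+\tfrac12\|\Xi_i^\perp\|^2\big)+\|\xi\phi\|^2\Big)\frac{dz}w .
\end{align*}

\begin{lemma}\label{flux}
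We have $\mathcal C\ge(13+16s)/15$.
\end{lemma}

\begin{proof}
In the collar, $T_y\mathbb S=TM\oplus\mathbb R\nu'$ with $\nu'=c(\nu-r^2zX)$. Put $G=cF|_{TM}$ and $\eta=cF(\nu',\nu')$. Since $F$ is symmetric and trace-free, for $v\in TM$ we have
\begin{gather*}
d_MY=G(I-zB),\qquad\tr G^\top=-\eta,\qquad c^2|F|^2=|G^\top|^2+2|G^\perp|^2+\eta^2,\\
\ip{Y_z}v=\ip{Gv}\nu,\qquad\ip{Y_z}\nu=c^2\eta,\qquad\ip{Y_z}X=-c^2z\eta .
\end{gather*}
For $z\ne0$ consider the following four moments. The alternative expressions come from integration by parts on $M$.
\begin{align*}
m_0&=\theta(Y,V)=(G,\zeta-z\zeta B),\\
m_1&=-(Y,\ell\phi\nu+B\nabla\phi)=-(G,\alpha-z\alpha B),\\
m_2&=-(Y,\sigma\phi\nu+B\nabla\phi)=(G,\beta-z\beta B),\\
m_3&=(Y,\phi X).
\end{align*}
Their derivatives are
\begin{align*}
m_0'&=\theta(G,\alpha)-\theta r^2c^2z(\eta,\phi),&m_1'&=-\ell c^2(\eta,\phi)-(G,\alpha B),\\
m_2'&=-c^2(\eta,\sigma\phi)-(G,\alpha B),&m_3'&=-c^2z(\eta,\phi).
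\end{align*}

The gradient on $M$ of $\ip Y{X+z\nu}$ is $(I-zB)Y^\top$. Pairing it with $\nabla\phi$ gives $(Y,\nabla\phi)=\ell m_3-zm_1$. Also $(d_MY,\phi\,dX)=-(Y,\nabla\phi)+\frac12m_3$. Therefore
\begin{equation}\label{tf}
(\eta,\phi)+z(G,\beta)+zm_1+\tfrac{1-\rho}2m_3=0 .
\end{equation}

Denote even and odd parts in $z$ by the superscripts $\mathrm e$ and $\mathrm o$. On $(0,1]$ let
\[
\Psi=p\,m_0^{\mathrm e}+W\big(1.3m_1^{\mathrm o}+0.8m_2^{\mathrm o}+0.35(1-\rho)m_3^{\mathrm e}\big).
\]
Differentiate, and eliminate $m_3^{\mathrm e}$ by the even part of \eqref{tf}. The result is
\[
-\Psi'=(G^{\mathrm e},\Xi_0)+(G^{\mathrm o},\Xi_1)+(\eta^{\mathrm e},\xi\phi).
\]
Since $\Psi(1)=0$, the Cauchy--Schwarz inequality and Lemmas \ref{tube} and \ref{reilly} give $\Psi(0+)^2\le\frac12(2\rho-1)Q\,\mathcal C$.

At $z=0+$, the jump condition gives $m_0^{\mathrm e}=\ell Q$, $m_1^{\mathrm o}=\ell$, $m_2^{\mathrm o}=s$ and $m_3^{\mathrm e}=Q$. Thus
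\[
\Psi(0+)=\Big(\frac\rho4+\frac{7(1-\rho)}{30}\Big)Q+\frac{13\rho+16s}{30},\qquad\Psi(0+)^2\ge\rho^2Q\,\frac{13+16s}{30}.
\]
The lemma follows because $\rho^2\ge2\rho-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We bound $\mathcal C$ from above. The following integrals over $[0,1]$ are elementary, since each integrand is a polynomial or a polynomial divided by $1+z$:
\begin{align*}
&\textstyle\int q^2(1+z^2)/w<0.467,&&\textstyle\int zq(1.6-0.7z)=0.182,\\
&\textstyle\int0.64z^2w<0.086,&&\textstyle\int(0.8-0.7z)^2w=0.212,\\
&\textstyle\int q(e+zd+zp)/w<0.766,&&\textstyle\int e^2/w<0.880,\\
&\textstyle\int(d+p)^2/w<1.103,&&\textstyle\int W^2/w<0.1125,\quad\int W=\frac14 .
\end{align*}
Let $\xi_0=(0.65+0.8\sigma)W-0.7w$. Checking $\sigma=\frac12$ and $\sigma=1$ and using convexity, we get $\int_0^1\xi_0^2/w<0.0833$. Since $z^2W\le0.1w$, $zp\le0.1w$ and $r^2\le\frac14$, we have $|\xi-\xi_0|\le0.65(1-\rho)W+0.037w$. Hence
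\[
\int_0^1\xi^2/w\le\big(0.32+0.22(1-\rho)\big)^2\le0.379-0.276\rho .
\]
Expanding the other squares, with $|B|_{\op}\le1$, gives
\begin{align*}
\mathcal C\le{}&0.467\|\zeta^\top\|^2+0.364\|\zeta^\top\|\|\beta B\|+0.086\|\beta B\|^2+0.212s\\
&+0.234\|\zeta^\perp\|^2+0.766\gamma+0.22\tau+0.379 .
\end{align*}
Use $0.364xy\le0.109x^2+0.304y^2$, the bound $\|\beta B\|^2\le\int\sigma^2\phi^2$, and Lemma \ref{zeta}. We obtain
\begin{align*}
\mathcal C&\le0.955+1.342\gamma-0.068\tau-0.972\frac{\gamma^2}\tau+\int(0.39\sigma^2+0.212\sigma)\phi^2\\
&\le0.955+0.828\gamma+\int(0.39\sigma^2+0.212\sigma)\phi^2\\
&\le\int(1.162+0.39\sigma^2+0.212\sigma)\phi^2\le\frac{13+16s}{15}-0.03 .
\end{align*}
The last inequality is again checked at $\sigma=\frac12$ and $\sigma=1$. This contradicts Lemma \ref{flux}. So the first eigenvalue is $\frac12$ and its eigenspace is $\{X_a\}$, which proves Theorem \ref{yau}.

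Finally suppose $1<\rho\le1+2c_0$. Repeat the argument, using the first eigenvalue $\frac12$ in the definition of $\mathcal D$ and in the bound for $Z$. Then $\gamma=\frac14+O(c_0)$, and $\tau\ge\gamma^2/(\ell\|\zeta\|^2)$ is bounded away from zero. Both bounds for $\mathcal C$ therefore change by $O(c_0)$. For small $c_0$ the contradiction remains.
\end{proof}

\section{The second fundamental form in high dimensions}

In this section we consider a sequence of hypersurfaces $M$ as in Section 2, with $n\to\infty$ and $S\not\equiv n$. We suppress the index and pass to subsequences freely.

\begin{theorem}\label{diffuse}
Along such a sequence, $\int\delta\to0$ and $\int f_4\to0$.
\end{theorem}

Let $v:M\to\mathbb R^{n+2}$ satisfy $Lv=\sigma v$ and $\|v\|\le1$. Define
\[
a_k(v)=\sup\|\ip vR\|,
\]
where $R$ runs over the $\mathbb R^{n+2}$-valued harmonic homogeneous polynomials of degree $k$ with $\|R\|_{\mathbb S}\le1$. Put $a_{-1}=0$. For such $R$, formula \eqref{LR} gives
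\begin{equation}\label{rec}
(L+\delta+\kappa_k-1)\ip vR=-\ip v{D^2R(\nu,\nu)}-2\dv\ip v{\nabla R}.
\end{equation}

\begin{lemma}\label{ind}
The right side of \eqref{rec} has $H^{-1}$ norm at most $C_k(a_{k-1}+a_{k-2})$. If $a_0,a_1,a_2\to0$, then $\|v\|\to0$.
\end{lemma}

\begin{proof}
For the first assertion, apply the definition of $a_j$ to each partial derivative of $R$ and sum the squares. For $k\ge3$ we have $\kappa_k-1\ge\frac12$, so $a_k\to0$ by induction. Lemma \ref{poly}(ii), applied to $v$, now gives $\|v\|^2\le Ck^{-1/4}+o(1)$ for every $k$.
\end{proof}

Let $b=\int\nu\otimes\nu$, a matrix of trace one. It is invertible. Otherwise some $X_a\not\equiv0$ would satisfy $\nabla^2X_a=-r^2X_aI$, and Obata's theorem \cite{Ob} and the Gauss equation would give $\sigma=0$.

\begin{lemma}\label{delta}
We have $\int\delta\to0$.
\end{lemma}

\begin{proof}
Suppose $\int\delta\to\delta_*\in(0,\frac12]$.

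First let $\delta_*=\frac12$. Since $\sigma\ge\frac12$ and $\sigma\not\equiv\frac12$, the form of $L-\sigma$ is negative definite on $\mathrm{span}\{1,X_a\}$. The functions $\nu_a$ lie in its kernel. Hence the form is nonpositive on a strictly larger space, and so on some $g\ne0$ orthogonal to $1$ and all $X_a$. By Lemma \ref{poly}(iii), $\|\nabla g\|^2\le(\frac12+o(1))\|g\|^2$. This contradicts Theorem \ref{gap}.

Now let $\delta_*<\frac12$. The lowest eigenvalue of $L+\delta$ is at most $\int\delta$. It stays away from $0$ by the Poincar\'e inequality. Suppose that the second eigenvalue is at most $\frac12+o(1)$. Then some $g\perp1$ with $\|g\|=1$ has $\int(|\nabla g|^2+\delta g^2)\le\frac12+o(1)$. By Theorem \ref{gap}, $g$ is $L^2$-close to a linear function. Hence $\int\delta X_a^2\to0$ for unit vectors $a$, contrary to Lemma \ref{slab}.

Thus the spectrum of $L+\delta$ stays away from $0$ and $\frac12$, and the operators in \eqref{rec} are uniformly invertible for $k=1,2$. Take $v=(n+2)^{-1/2}b^{-1/2}\nu$. Then $a_0=(n+2)^{-1/2}\to0$, hence $a_1,a_2\to0$. But $\|v\|=1$, contradicting Lemma \ref{ind}.
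\end{proof}

\begin{lemma}\label{lin}
If matrices $K$ satisfy $|K|\le1$ and $|K|_{\op}\to0$, then $\|\ip\nu{KX}\|\to0$.
\end{lemma}

\begin{proof}
Let $g=\ip\nu{KX}$, which is bounded in every $L^p$. By \eqref{rec} and Lemma \ref{delta},
\[
(L-\tfrac12)g=-\delta g-2\dv(K^t\nu)^\top\to0\quad\text{in }H^{-1}.
\]
By Theorem \ref{gap}, $\|g-tX_a\|\to0$ for some $t\ge0$ and $|a|=1$. Lemma \ref{slab} bounds $\|X_a\|$ from below, so $t$ is bounded.

The function $|KX|^2$ has mean at most $2$, and its gradient tends to $0$ in $L^2$. Also $\|\ip a{KX}\|\to0$. Writing $g=\ip{\nu-\nu_aa}{KX}+\nu_a\ip a{KX}$, we obtain
\[
t^2X_a^2\le2|\nabla X_a|^2+o(1),
\]
where the error tends to $0$ in measure and hence in every $L^p$. For each fixed integer $j\ge1$,
\[
\int X_a^{2j}=2(2j-1)\int X_a^{2j-2}|\nabla X_a|^2\ge(2j-1)t^2\int X_a^{2j}-o(1).
\]
So $\limsup t^2\le1/(2j-1)$ for all $j$, and $t\to0$.
\end{proof}

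\begin{lemma}\label{tight}
Suppose $\int f_4$ stays away from $0$. Let $m\to\infty$ at any rate, and let $\Pi$ project onto eigenvectors of $b$ for its $m$ largest eigenvalues. Then $\|(I-\Pi)\nu\|\to0$.
\end{lemma}

\begin{proof}
Let $v=(I-\Pi)\nu$. Then $a_0^2\le1/m\to0$.

To estimate $a_1$, let $|K|\le1$ and split the singular values of $(I-\Pi)K$ at a level $t\to0$. Lemma \ref{lin} handles the small ones. There are at most $t^{-2}$ large ones, and each contributes $O(a_0^{1/2})$ by H\"older's inequality. Letting $t\to0$ slowly gives $a_1\to0$.

By Lemma \ref{ind} it remains to show $a_2\to0$. Suppose that $a_2$ stays away from $0$. For $k=2$, equation \eqref{rec} gives $\|\nabla\ip vR\|\to0$ uniformly in $R$. Hence the tensor
\[
\Theta=\int v\otimes\Big(X\otimes X-\frac{2n}{n+2}I\Big)
\]
has norm bounded above and away from $0$. Put $R=\Theta(X,X)$. Then $\ip\nu R=\ip vR=|\Theta|^2+o(1)$ in $H^1$. Since $\|\ip\nu{DR}\|\lesssim a_1$, differentiation gives $\|BR^\top\|\to0$.

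Contracting any one slot of $\Theta$ with a unit vector gives a tensor of norm $O(a_0+a_1)$. Lemma \ref{poly}(i) and (iv), applied to $(DR)^tDR$, therefore give $|DR|_{\op}\to0$ in every $L^p$. By \eqref{divB} and \eqref{tan},
\[
\dv(B^kR^\top)=\tfrac1k\ip R{\nabla f_k}+|\Theta|^2f_{k+1}+o(1)\quad\text{in }L^1,\qquad k=2,3 .
\]
The functions $\dv R^\top$ and $|\nabla f_3|$ are bounded in $L^2$, by \eqref{boch} and \eqref{basic}. Multiply the identity for $k=2$ by $f_3$ and integrate by parts, using $\nabla f_2=-\nabla\delta$. This gives $\|f_3\|\to0$. Integrating the identity for $k=3$ then gives $\int f_4\to0$, a contradiction.
\end{proof}

The function $H$ in the next proof plays the role of the dilation eigenfunction of a self-shrinker \cite{CM}.

\begin{lemma}\label{dil}
Let $\Pi$ be orthogonal projections of rank $m$, with $\|(I-\Pi)\nu\|\to0$, $m/n\to0$ and $\sqrt m\|\delta\|_4\to0$. There are $t>0$ and $d\in\mathbb R^{n+2}$, with $t+|d|=1$ and $|d|\ge\frac15$ for large $n$, such that $W=t(\Pi X)^\top$ satisfies, in $L^2$,
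\begin{gather}
t\ip\nu{\Pi X}-X_d\to0,\qquad BW+d^\top\to0,\label{W1}\\
\nabla_WB+(t+\nu_d)B+X_dB^2\to0 .\label{W2}
\end{gather}
Moreover $E:=t+\nu_d+f_3X_d\to0$ in $L^4$. Finally, for $\psi$ bounded in $H^1\cap L^\infty$,
\begin{equation}\label{weak}
\sqrt m\,\|g\|_4\to0\quad\Longrightarrow\quad\int\psi\ip W{\nabla g}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $v=(I-\Pi)\nu$ and $H=\ip\nu{\Pi X}$. Since $Lv=\sigma v$, we have $v\to0$ in $H^1$. Then $v^\top\to0$ in $H^1$ by \eqref{tan}. Also $\|\Pi X\|_p\lesssim\sqrt m$. Hence \eqref{rec} and \eqref{boch} give
\[
(L-\tfrac12)H=-\delta H+2\dv v^\top\to0\quad\text{in }L^2 .
\]
By Theorem \ref{gap} and \eqref{boch}, $H-X_a\to0$ in $H^2$ for some $a$. Put $t=1/(1+|a|)$ and $d=ta$. The formula $\nabla H=-v^\top-B(\Pi X)^\top$ gives \eqref{W1}. Differentiate it using \eqref{tan} and the Codazzi equation, and compare with $\nabla^2X_a=\nu_aB-r^2X_aI$. This gives \eqref{W2}.

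Integration by parts proves \eqref{weak}, since $\|W\|_4+\|\dv W\|\lesssim\sqrt m$.

Pairing \eqref{W2} with $B$ gives $E-\frac12\ip W{\nabla\delta}\to0$ in $L^2$. Apply \eqref{weak} with $g=\delta$ and $\psi=E/(1+X_d^2)$. We find $E\to0$ in measure, hence in $L^4$. Since $\|E\|\ge t-3|d|$, we get $|d|\ge\frac15$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diffuse}]
Suppose that $\int f_4$ stays away from $0$. By Lemmas \ref{delta} and \ref{tight}, Lemma \ref{dil} applies whenever $m\to\infty$ slowly enough. Pairing \eqref{W2} with $B^2$ gives
\begin{equation}\label{W3}
\tfrac13\ip W{\nabla f_3}+(t+\nu_d)f_3+f_4X_d\to0\quad\text{in }L^2 .
\end{equation}
If $\|f_3\|\to0$, choose $m$ so that also $\sqrt m\|f_3\|_4\to0$. Test \eqref{W3} against $f_4X_d/(1+X_d^2)$ and use \eqref{weak}. Then $f_4X_d\to0$ in measure, contrary to Lemma \ref{slab}. So we may assume that $\|f_3\|$ stays away from $0$. By Lemma \ref{slab} there is then $c_1>0$ with
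\begin{equation}\label{coer}
\|f_3X_a\|\ge c_1|a|\quad\text{for all }a .
\end{equation}

Apply Lemma \ref{dil} repeatedly to obtain sequences $\Pi_k,t_k,d_k,W_k,E_k$ for $k=1,2,\dots$. At stage $k$, take the projection of Lemma \ref{tight} and enlarge its range to contain $d_1,\dots,d_{k-1}$. Let its rank $m_k$ grow so slowly that $\sqrt{m_k}\|E_j\|_4\to0$ for all $j<k$.

Fix $\eta>0$. Since $\|\nu_d\|^2=\ip{bd}d$ and $\tr b=1$, the set $\{t+\nu_d:|t|,|d|\le1\}$ is totally bounded in $L^2$, uniformly in $n$. By the pigeonhole principle, \eqref{coer} and $E_j\to0$, there are fixed $j<k$ with $|d_j-d_k|\le\eta$ along a subsequence. Write $x=X_{d_j}$ and $x'=X_{d_k}$. By \eqref{W1} and \eqref{W3}, up to $o(1)$ in $L^1$,
\[
\ip{W_k}{\nabla E_j}=\ip{\nabla x}{\nabla x'}+f_3(t_kx-\nu_{d_j}x')-3x\big((t_k+\nu_{d_k})f_3+f_4x'\big).
\]
Test this against $\psi(x)=(1-|x|/\tau)_+$, with $\tau$ small and fixed. By \eqref{weak} and Lemma \ref{slab},
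\[
\int\psi(x)|\nabla x|^2\lesssim\tau^{10/9}+\eta+o(1).
\]
On the other hand, $Lx=\frac12x$ and Lemma \ref{slab} give
\[
\int\psi(x)|\nabla x|^2=\frac12\int\Big(x\int_0^x\psi\Big)\ge\frac\tau4\int_{\{|x|\ge\tau\}}|x|\gtrsim\tau .
\]
Choosing $\tau$ small and then $\eta\ll\tau$ gives a contradiction.
\end{proof}

\section{Proof of the main theorem}

Let $C$ be a symmetric $3$-tensor on $\mathbb R^N$. We write $C(u)$ for the matrix and $C(u,v)$ for the vector obtained by contraction. Put
\begin{gather*}
P_{ab}=\sum_{i,j}C_{aij}C_{bij},\\
\mathcal J(u,v,w)=C(u,C(v,w))+C(v,C(w,u))+C(w,C(u,v)).
\end{gather*}

\begin{lemma}\label{alg}
There is no sequence of such tensors, with $N\to\infty$, for which $|P-I|^2=o(N)$ and $|\mathcal J|^2=o(N)$.
\end{lemma}

\begin{proof}
Regard $C$ as a map $\mathbb R^N\to\mathbb R^N\otimes\mathbb R^N$. Then $P=C^tC$, and $\mathcal J$ is a sum of three index permutations of $CC^t$.

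We first reduce to $P\le2I$. Let $\Pi$ be the spectral projection of $P$ for $[0,2]$, and obtain $C'$ by applying $\Pi$ in all three slots. We have $\tr P^2(I-\Pi)=o(N)$. The map $C\Pi-C'$ has bounded operator norm, and $|C\Pi-C'|^2=o(N)$. Hence $C-C'$ has Schatten $4$-norm $o(N^{1/4})$, while that of $C$ is $O(N^{1/4})$. So $C'$ satisfies both hypotheses, and we replace $C$ by $C'$.

Define the product $uv=C(u,v)$, and evaluate multilinear monomials on independent standard Gaussian vectors. If $u,v$ are independent and centered with covariances $\Sigma_u,\Sigma_v$, then $uv$ has covariance $C^t(\Sigma_u\otimes\Sigma_v)C$. Note that $\tr C^t(A\otimes I)C=\tr PA$. By induction, the covariance of each fixed monomial has bounded operator norm and is within $o(N)$ of $I$ in trace norm. This has three consequences:
\begin{itemize}
\item each monomial has mean square $N+o(N)$;
\item $\mathcal J$, evaluated on monomials in disjoint variables, has mean square $o(N)$;
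\item multiplication by an independent monomial increases a mean square by at most a bounded factor.
\end{itemize}
It is therefore enough to show that some multilinear monomial vanishes as a formal consequence of commutativity and $\mathcal J=0$.

In the free algebra with these identities on countably many generators, the multiplication operators satisfy $M_{uv}=-(M_uM_v+M_vM_u)$. So $u\mapsto-2M_u$ is a homomorphism onto a special Jordan algebra satisfying $a^3=0$, and its kernel has zero multiplication. By Zel'manov--Skosyrskii \cite{ZS}, a special Jordan nil-algebra of bounded index in characteristic zero is solvable. Hence the free algebra is solvable. That is, one of the monomials $x_1x_2$, $(x_1x_2)(x_3x_4),\dots$ vanishes in it.
\end{proof}

\begin{proof}[Proof of Main Theorem]
If $S\equiv n$, then $M$ is a Clifford torus \cite{CDK,La}. So if the theorem fails, there is a sequence as in Section 4. Put $\varepsilon^2=\int f_4$. By Theorem \ref{diffuse} and $f_4\ge\sigma^2/n$,
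\[
\varepsilon\to0,\qquad n^{-1}\le4\varepsilon^2 .
\]

\emph{Step 1. The second fundamental form is almost linear.} Extend $B$ by zero to a matrix-valued function $\hat B$ acting on $\mathbb R^{n+2}$. Then $|d\hat B|^2=|\nabla B|^2+2f_4+\sigma/n$, and \eqref{basic} gives
\begin{equation}\label{exc}
\|d\hat B\|^2-\tfrac12\|\hat B\|^2\le4\varepsilon^2-\tfrac12\int\delta .
\end{equation}
Let $K$ be symmetric. Integrating $\dv(K\nu)^\top$, and \eqref{rec} with $R=KX$, we get
\[
\int\tr K\hat B=-\tfrac12\int\ip\nu{KX}=-\int\delta\ip\nu{KX}.
\]
Hence $|\int\hat B|\lesssim(\int\delta)^{3/4}$. Let $\hat B_1$ be the componentwise projection of $\hat B$ onto the linear functions. Since $\int\delta\to0$, Theorem \ref{gap} and \eqref{exc} give
\begin{equation}\label{small}
\int\delta\lesssim\varepsilon^2,\qquad\|\hat B-\hat B_1\|_{H^1}\lesssim\varepsilon .
\end{equation}

From \eqref{basic} we have $\int\sigma\nu\otimes\nu=\int\hat B^2$, so $|b|\le2\varepsilon$. We also have
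\begin{equation}\label{gram}
\int X\otimes X=\frac{2n}{n+1}(I-b).
\end{equation}
Define $C=-\frac12\int\hat B\otimes X$. The tangential part of a rotation field is divergence-free on $M$, and so it is $L^2$-orthogonal to each $\nabla\nu_a=-\hat Ba$. Thus $C$ is totally symmetric. It is trace-free because $\hat B$ is. By \eqref{small} and \eqref{gram},
\[
\Phi:=\hat B+C(X)\quad\text{satisfies}\quad\|\Phi\|_{H^1}\lesssim\varepsilon .
\]
Bessel's inequality gives $P\le\int\hat B^2$. Hence $|C|\le1$ and $|P|\le\varepsilon$.

We record two bounds for contractions of copies of $C$. A contraction within one copy vanishes. Two copies joined in one or two pairs of indices give a tensor of norm $|P|$. Three copies joined in a connected way give a tensor of norm at most $|P|_{\op}^{1/2}|P|\le\varepsilon^{3/2}$, because one can always remove a copy with a free index and leave the other two joined. By Lemma \ref{poly}, the same bounds hold up to constants, in $\|\cdot\|_{\mathbb S}$ and in every $L^p(M)$, after $X$ is inserted in any free slots. We call these the \emph{contraction bounds}.

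In particular $\|C(X)^2\|_p\lesssim|P|$, so $|C(X)|_{\op}=O(\varepsilon^{1/2})$ in every $L^p$. Since $f_4\lesssim|C(X)^2|^2+\min(|\Phi|^2,1)|\Phi|^2$, Lemma \ref{poly}(iii) gives $\varepsilon^2\lesssim|P|^2+o(\varepsilon^2)$. Therefore
\begin{equation}\label{Peps}
\varepsilon\lesssim|P|\le\varepsilon .
\end{equation}

Put $R=\frac12C(X,X)$ and $\omega=\nu-R$. Then $d\omega=-\Phi|_{TM}$. Also $\int\nu=\int\delta\nu=O(\varepsilon^2)$, and $\int R=O(\varepsilon^{3/2})$ by \eqref{gram}. The Poincar\'e inequality gives
\begin{equation}\label{omega}
\|\omega\|\lesssim\varepsilon .
\end{equation}

\emph{Step 2. Cartan's equation almost holds on $M$.} Let $Z=C(X)R=D(\frac12|R|^2)$, which is $O(\varepsilon)$ by the contraction bounds. We claim that
\begin{equation}\label{cartan}
\|Z-X/n\|_1=o(\varepsilon).
\end{equation}
Using \eqref{divB}, \eqref{tan} and the vanishing trace of $C$, we compute
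\[
\dv\big(BR^\top+(C(X)\nu)^\top\big)=-(\delta+\tfrac1n)\ip R\nu-C(\nu,\nu,\nu).
\]
The vector field on the left is $Z^\top-B\omega^\top+(C(X)\omega)^\top$. Test the identity against $g=\frac12|R|^2-\frac12\int|R|^2$. We have $\nabla g=Z^\top$. We also have $\|g\|_p\lesssim\varepsilon$, by the Poincar\'e inequality on $\mathbb S$ and Lemma \ref{poly}(i).

Both $|B|_{\op}$ and $|C(X)|_{\op}$ are $O(\varepsilon^{1/2})$ in $L^4$. So the terms containing $\omega$ contribute $O(\varepsilon^{5/2})$. By \eqref{small}, $\|\delta+\frac1n\|_{4/3}\lesssim\varepsilon^{3/2}$, so the first term on the right also contributes $O(\varepsilon^{5/2})$. For the last term, note that
\[
|\nabla(C(\nu,\nu,\nu))|\le3|B|_{\op}\big(|C(R)|+\varepsilon^{1/2}|\omega|\big),
\]
which is $O(\varepsilon^{3/2})$ in $L^2$. Since $\int g=0$, the Poincar\'e inequality bounds its contribution by $O(\varepsilon^{5/2})$ as well. Hence $\|Z^\top\|^2\lesssim\varepsilon^{5/2}$.

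Next, $\ip Z\nu=C(X,R,R)+\ip Z\omega=O(\varepsilon^{3/2})$ in $L^1$. Finally $\ip ZX=2|R|^2=2+O(\varepsilon)$ in $L^1$, so the radial part of $Z$ is $X/n+O(\varepsilon^2)$. This proves \eqref{cartan}.

\emph{Step 3. Differentiating the equation.} Let $Z_j=D^j(Z-X/n)$. Its homogeneous parts are $O(\varepsilon)$ in $\|\cdot\|_{\mathbb S}$. We show by induction that $\|Z_j\|_1=o(\varepsilon)$ for $j\le3$.

Assume this for some $j\le2$. Since $\|Z_j\|_4\lesssim\varepsilon$, interpolation gives $\|Z_j\|=o(\varepsilon)$. The tangential derivatives then satisfy $\|\nabla Z_j\|^2\le\|Z_j\|\|LZ_j\|=o(\varepsilon^2)$. The radial derivative is $O(r\varepsilon)$ by homogeneity. The normal derivative is
\[
D^{j+1}Z(R)+D^{j+1}Z(\omega)+O(1/n),
\]
which is $O(\varepsilon^{3/2})$ in $L^1$ by the contraction bounds and \eqref{omega}. This completes the induction.

Now $Z_3=\mathcal J$ is constant, and $Z_1=C(X)^2+C(R)-I/n$ has mean $2P-I/n+O(\varepsilon^2)$ by \eqref{gram}. Therefore
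\[
|2P-I/n|=o(\varepsilon),\qquad|\mathcal J|=o(\varepsilon).
\]
The first estimate and \eqref{Peps} give $\varepsilon\lesssim n^{-1/2}$. So the tensors $\sqrt{2n}\,C$ on $\mathbb R^{n+2}$ contradict Lemma \ref{alg}.
\end{proof}

\begin{rmk}
Cartan's hypersurface of dimension $24$ shows that $n_0\ge25$. Sections 4 and 5 argue by contradiction and give no explicit value of $n_0$. The second pinching problem remains open below $n_0$, and for immersed hypersurfaces.
\end{rmk}

The lower bound $S\ge n$ is used in the numerical estimate of Section 3 and in Section 4. It is natural to ask whether it is needed.

\begin{problem}
Is every compact embedded minimal hypersurface in $\mathbb S^{n+1}$ with $S\le2n$ isoparametric?
\end{problem}

\end{document}
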